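\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\title[Rigidity and exotic models for compact Lie groups]{Rigidity and exotic models for $v_1$-local equivariant stable homotopy theory of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\incl}{incl}
\DeclareMathOperator{\pinch}{pinch}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
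\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\SpG}{\Sp_G}
\newcommand{\LSpG}{L_{v_1}\Sp_G}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\bL}{\overline{\Lambda}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the compact Lie groups $G$ and primes $p$ for which the $v_1$-local $G$-equivariant stable homotopy category has a unique $G$-equivariant model. At $p=2$ this always holds, and no compatibility with the Mackey structure has to be assumed. At an odd prime it holds if and only if every closed subgroup with semisimple identity component has an element of order $p$ in its Weyl group. Thus tori and unitary groups are rigid at every prime, whereas every finite group has an exotic model at every odd prime. This extends the rigidity theorem of Patchkoria and Roitzheim and settles the case they left open. The same method proves Patchkoria's integral equivariant rigidity conjecture.
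\end{abstract}
\maketitle

\section*{Introduction}
\setcounter{section}{1}

Passing from a stable model category $\C$ to its triangulated homotopy category $\Ho(\C)$ discards mapping spectra and other higher structure. Sometimes this structure can be reconstructed. One calls $\Ho(\C)$ \emph{rigid} if every stable model category with the same triangulated homotopy category is Quillen equivalent to $\C$. A model for which this fails is called \emph{exotic}.

Schwede proved that the stable homotopy category is rigid \cite{Sch01,Sch07}. For $K_{(p)}$-local spectra the answer depends on the prime. Roitzheim established rigidity at $p=2$ \cite{Roi07}, and Ishak did the same for $K(1)$-local spectra \cite{Ish}. At odd primes there is an algebraic exotic model, going back to Bousfield and Franke \cite{Bou85,Fra96}. The comparison with it is triangulated for $p\geq 5$ by \cite{Pat17}. For $p=3$ this follows by combining the algebraicity theorem of Patchkoria and Pstr\k{a}gowski \cite{PP} with \cite[Theorem B.6]{Pst}.

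In the equivariant setting one compares models that carry an action of $G$-spaces. Let $G$ be finite. Patchkoria showed that $2$-local $G$-spectra have a unique such model, provided the equivalence of homotopy categories respects orbits, restrictions, conjugations and transfers. He conjectured that the same is true integrally \cite[Conjecture 1.1.2]{Pat16}. Under the same hypotheses, Patchkoria and Roitzheim proved uniqueness for the category $\LSpG$ of $v_1$-local $G$-spectra at $p=2$ \cite[Theorem 1.1]{PR}. They also built an exotic model for $p\geq5$ not dividing $|G|$, and they left open the odd primes dividing $|G|$. The equivariant algebraicity results of \cite{PP} likewise assume that $|G|$ is prime to $p$.

We settle the $v_1$-local problem for all compact Lie groups and all primes. Let $\C$ be a \emph{$G$-spectral model category}, that is, a model category enriched, tensored and cotensored over orthogonal $G$-spectra subject to the usual axioms. We call an equivalence of triangulated categories $\Psi\colon\Ho(\LSpG)\to\Ho(\C)$ \emph{orbit-preserving} if there exist isomorphisms
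\begin{equation}\label{eq:orbits}
\Psi(L_{v_1}\Sigma^\infty G/H_+)\cong G/H_+\wedge^{\mathbf L}\Psi(L_{v_1}S^0_G)
\quad\text{for all closed subgroups } H\leq G.
\end{equation}
No naturality is required of them. We call a closed subgroup $H$ \emph{$p$-exceptional} if its identity component is semisimple (possibly trivial) and its Weyl group $W_G(H)$ is finite of order prime to $p$.

\begin{theorem}\label{main}
Let $G$ be a compact Lie group, and let $\LSpG$ be the category of orthogonal $G$-spectra with the $v_1$-local model structure at a prime $p$.
\begin{enumerate}
\item[(i)] Suppose that $p=2$ or that $G$ has no $p$-exceptional subgroup. Then for every $G$-spectral model category $\C$ with an orbit-preserving equivalence $\Psi\colon\Ho(\LSpG)\to\Ho(\C)$, there is a $G$-spectral Quillen equivalence $\LSpG\rightleftarrows\C$.
\item[(ii)] Suppose that $p$ is odd and that $G$ has a $p$-exceptional subgroup. Then there is a cofibrantly generated, proper, $G$-spectral model category $\C$ which admits an orbit-preserving equivalence but is not Quillen equivalent to $\LSpG$. The isomorphisms \eqref{eq:orbits} can be chosen natural for all stable maps of degree zero between orbits, in particular for restrictions, conjugations and transfers.
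\end{enumerate}
\end{theorem}

For finite $G$, every cofibrantly generated, proper, $G$-equivariant stable model category is $G$-$\Top_*$-Quillen equivalent to a $G$-spectral one \cite[Proposition 3.1.2]{Pat16}. So part (i) contains the rigidity theorem of \cite{PR} and shows that its naturality hypothesis is unnecessary. Part (ii) decides the open case of \cite{PR}. In positive dimensions both outcomes occur at odd primes.

\begin{corollary}\label{examples}
Let $p$ be odd. If the identity component of $G$ is semisimple, for instance if $G$ is finite, then $\Ho(\LSpG)$ has an exotic $G$-equivariant model. If the centre of $G$ has positive dimension, or if $G$ is a $p$-toral group of positive dimension, then $\Ho(\LSpG)$ is rigid in the sense of Theorem \ref{main}(i).
\end{corollary}

The argument also applies before localisation. There it gives Patchkoria's conjecture, again for compact Lie groups and without naturality. Orbit-preserving equivalences are defined as above, with $L_{v_1}$ omitted.

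\begin{theorem}\label{integral}
Let $G$ be a compact Lie group and $\C$ a $G$-spectral model category with an orbit-preserving equivalence $\Ho(\SpG)\to\Ho(\C)$. Then there is a $G$-spectral Quillen equivalence $\SpG\rightleftarrows\C$.
\end{theorem}

To prove rigidity we write $\C$ as modules over a $G$-ring spectrum $R$ and identify each geometric fixed point spectrum $\Phi^HR$. The idea of studying an exact functor that fixes the sphere is Schwede's, and geometric fixed points already drive the inductions in \cite{Pat16,PR}. Here we attach to each $H$ a \emph{non-equivariant} exact functor, so that at $p=2$ Roitzheim's calculation applies as it stands. At odd primes the only obstruction is the vanishing of $\alpha_1$ in $\pi_*\Phi^HR$, as in \cite{Roi07} for the trivial group. We exclude this vanishing when $W_G(H)$ has an element of order $p$, using that $K(1)^*(BC_p)$ has rank $p$. A limit argument then deals with the subgroups whose identity component is not semisimple.

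For the exotic model we show that the part of $\LSpG$ lying over an exceptional subgroup is attached to the rest only rationally. This rests on Tate vanishing \cite{GS96,HS96,Kuh04}, in the form given by Balmer and Sanders \cite{BS17}. We replace this one part by Franke's model and keep all the others. The comparison uses the filtered methods of \cite{Pst,PP,Bark}.

\bigskip
The paper is arranged as follows. Section \ref{sec:background} fixes notation. In Section \ref{sec:local} we isolate the part of $\LSpG$ over an exceptional subgroup. Section \ref{sec:functor} constructs the Quillen functor and the non-equivariant functors, and Section \ref{sec:calculation} contains the calculations. We prove the rigidity statements in Section \ref{sec:equivalence} and construct the exotic models in Section \ref{sec:exotic}.

\section{Background and conventions}\label{sec:background}

Throughout, $G$ is a compact Lie group, subgroups are closed, and $\SpG$ is the model category of orthogonal $G$-spectra on a complete universe \cite{MM02}. Except when speaking of Quillen functors, we work in the underlying $\infty$-categories, so all constructions are derived. We write $\Hom$ for function spectra and function $G$-spectra, and $\Map$ for mapping spaces. We omit $\Sigma^\infty$ and inflation from the notation. For an $\infty$-category $\ZZ$ and a compact Lie group $W$, the $\infty$-category of objects of $\ZZ$ with $W$-action is $\ZZ^{BW}$.

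Put $q=2p-2$. Let $M$ be the mod-$p$ Moore spectrum, with maps $\incl\colon S^0\to M$ and $\pinch\colon M\to S^1$. Let $V(1)$ be the cofibre of the Adams self-map of $M$, which is $v_1\colon\Sigma^qM\to M$ for odd $p$ and $v_1^4\colon\Sigma^8M\to M$ for $p=2$. Localisation $L_1$ at $K_{(p)}$ is smashing. Its acyclic spectra form the localising subcategory generated by $V(1)$ and the Moore spectra at the other primes \cite[Section 4]{Bou79}. The ring $\pi_0L_1S^0$ is $\Z_{(p)}$ modulo its torsion, which is nilpotent, and all other homotopy groups of $L_1S^0$ are torsion \cite[Section 8]{Rav84}.

For $H\leq G$ with Weyl group $W=W_G(H)$, we regard geometric fixed points as a symmetric monoidal, colimit-preserving functor $\Phi^H\colon\SpG\to\Sp^{BW}$. It takes $G/K_+$ to $(G/K)^H_+$, and these functors jointly detect equivalences \cite{LMS,MM02}. Let $\PP(H|G)$ be the family of conjugates of proper subgroups of $H$. Then
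\begin{equation}\label{eq:geom}
\pi_*\Phi^HY\cong[G/H_+,\widetilde E\PP(H|G)\wedge Y]^G_*\cong\colim_V\pi_*^H(S^V\wedge Y),
\end{equation}
where $V$ runs over the finite-dimensional $H$-representations with $V^H=0$. The $W$-space $(G/K)^H$ is a finite disjoint union of orbits \cite[Corollary II.5.7]{Bre72}. We recall the following standard fact.

\begin{lemma}\label{lem:rho}
The right adjoint $\rho\colon\Sp^{BW}\to\SpG$ of $\Phi^H$ is fully faithful. Its essential image consists of the $Y$ such that $[Z,Y]^G_*=0$ whenever $\Phi^HZ\simeq0$.
\end{lemma}

\begin{proof}
By adjunction, $(\rho N)^K\simeq\Hom((G/K)^H_+,N)^{hW}$. This is zero for $K<H$ and is $N$ for $K=H$. Hence $(\rho N)^H\simeq\Phi^H\rho N$, and the counit is an equivalence. The second claim is the usual description of local objects.
\end{proof}

The space $\Sub(H)$ of subgroups of $H$ is compact in the Hausdorff metric. We use the following result; see the main theorem of \cite{CKKP}.
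\begin{equation}\label{eq:isolated}
\text{$H$ is isolated in $\Sub(H)$ if and only if its identity component is semisimple.}
\end{equation}
For $x$ in the Burnside ring $A(H)=\pi_0^HS^0$, let $\phi_K(x)$ be the degree of $\Phi^Kx$. This is a locally constant function of $K\in\Sub(H)$, and $\phi_K([H/L])$ is the Euler characteristic of $(H/L)^K$. If $K$ is normal of index $p$ in $K'$, then $\phi_K\equiv\phi_{K'}\pmod p$. See \cite[Chapter IV]{tD87} and \cite[Chapter V]{LMS}.

\section{$v_1$-local $G$-spectra}\label{sec:local}

As in \cite{PR}, the model category $\LSpG$ is the left Bousfield localisation of $p$-local $G$-spectra at the smash products of the Adams map with all $G/H_+$. A $G$-spectrum $Y$ is local if and only if every $Y^H$ is $K_{(p)}$-local. Since $(Y\wedge L_1S^0)^H\simeq Y^H\wedge L_1S^0$, the localisation is $Y\mapsto Y\wedge L_1S^0$. In particular, local $G$-spectra have $K_{(p)}$-local geometric fixed points, and the objects $G/H_+\wedge L_1S^0$ are compact generators.

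The two results of this section are needed only for the exotic models.

\begin{proposition}\label{prop:tate}
Let $H$ be a compact Lie group with semisimple identity component, and let $\PP$ be its family of proper subgroups. For every $v_1$-local $H$-spectrum $Y$, the spectrum $\Phi^H\Hom(E\PP_+,Y)$ is rational.
\end{proposition}

\begin{proof}
We first construct a finite $H$-spectrum $Z$ with $K(1)_*\Phi^HZ\neq0$ and $K(1)_*\Phi^KZ=0$ for all $K<H$. By \eqref{eq:isolated}, the space $\Sub(H)\setminus\{H\}$ is compact. So it suffices to find, for each $K<H$, a finite $Z_K$ with $K(1)_*\Phi^HZ_K\neq0$ and $K(1)_*\Phi^{K'}Z_K=0$ for all $K'$ near $K$. By the K\"unneth formula, a finite smash product of the $Z_K$ will then do.

We follow the usual analysis of prime ideals in the Burnside ring \cite{tD87}. Let $\mathcal Q\subseteq\Sub(H)$ be the closed set of those $K$ with $\phi_K\equiv\phi_H\pmod p$ on $A(H)$. If $K\notin\mathcal Q$, there is an $x\in A(H)$ with $\phi_H(x)=0$ and $p\nmid\phi_K(x)$. We take $Z_K$ to be the cofibre of $x$.

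Now let $K\in\mathcal Q\setminus\{H\}$. This set is compact, so it contains the closure of the union of any chain in it. By Zorn's lemma, $K$ lies in a maximal element $N$ of $\mathcal Q\setminus\{H\}$. If $W_H(N)$ were finite of order prime to $p$, then $\phi_N([H/N])=|W_H(N)|$ and $\phi_H([H/N])=0$ would contradict $N\in\mathcal Q$. So $W_H(N)$ has an element of order $p$, and $N$ is normal of index $p$ in some $N'\leq H$. Then $N'\in\mathcal Q$, and maximality gives $N'=H$. By \cite[Section 7]{BS17}, there is a finite $C_p$-spectrum whose underlying spectrum is $K(1)$-acyclic and whose geometric $C_p$-fixed points are not. Let $Z_K$ be its inflation along $H\to H/N\cong C_p$. This works because the subgroups of $N$ form an open subset of $\Sub(H)$.

A finite $K(1)$-acyclic spectrum is $K_{(p)}$-acyclic. Hence $Z\wedge Y$ restricts to zero on every proper subgroup, and
\[
Z\wedge\Hom(E\PP_+,Y)\simeq\Hom(E\PP_+,Z\wedge Y)\simeq0.
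\]
By the thick subcategory theorem \cite{HS98}, $M$ lies in the thick subcategory generated by $(\Phi^HZ)_{(p)}$. Thus $M$ annihilates the $p$-local spectrum $\Phi^H\Hom(E\PP_+,Y)$, which is therefore rational.
\end{proof}

\begin{proposition}\label{prop:split}
Let $H\leq G$ be $p$-exceptional and $W=W_G(H)$.
\begin{enumerate}
\item[(a)] There is an idempotent commutative $G$-ring spectrum $E$ with $\Phi^KE\simeq S^0_{(p)}$ if $K$ is conjugate to $H$, and $\Phi^KE\simeq0$ otherwise.
\item[(b)] The functor $\Phi^H\colon\Mod(E)\to\Sp_{(p)}^{BW}$ is a symmetric monoidal equivalence.
\item[(c)] Let $I$ be the fibre of $S^0_{(p)}\to E$, and call a $p$-local $G$-spectrum $Y$ \emph{complete} if $Y\to\Hom(I,Y)$ is an equivalence. If $Y$ is complete and $v_1$-local, then $\Phi^HY$ is rational.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the family of subgroups containing no conjugate of $H$, and let $x=[G/H]\in A(G)$. Then $\phi_H(x)=|W|$ is prime to $p$, and $\phi_K(x)=0$ unless $K$ is subconjugate to $H$. So $E=\widetilde E\mathcal F\wedge S^0_{(p)}[x^{-1}]$ satisfies (a).

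By (a), $\Phi^H$ is conservative on $E$-modules and $\Phi^HI\simeq0$. If $N$ is $p$-local, Lemma \ref{lem:rho} gives $\Hom(I,\rho N)\simeq0$, so $\rho N$ is an $E$-module. A conservative functor with a fully faithful right adjoint is an equivalence, which proves (b). Finally, the restriction of $I$ to $H$ is the $p$-localisation of $E\PP_+$, so (c) follows from Proposition \ref{prop:tate}.
\end{proof}

\section{The Quillen functor}\label{sec:functor}

We treat Theorems \ref{main}(i) and \ref{integral} together. Let $(\D,\bS)$ denote either $(\LSpG,L_1S^0)$ or $(\SpG,S^0)$. In the second case every spectrum counts as local. We view $\Ho(\D)$ as a full subcategory of $\Ho(\SpG)$.

Fix an orbit-preserving equivalence $\Psi\colon\Ho(\D)\to\Ho(\C)$ and a fibrant and cofibrant $X\in\C$ representing $\Psi(\bS)$. Then $R=\Hom(X,X)$ is an orthogonal $G$-ring spectrum, and its right modules form a model category $\Mod(R)$ \cite[Section III.7]{MM02}. The next lemma is Morita theory as in \cite{SS03}.

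\begin{lemma}\label{lem:morita}
The adjunction $-\wedge_RX\colon\Mod(R)\rightleftarrows\C\colon\Hom(X,-)$ is a Quillen equivalence. If the unit $S^0\to\Phi^HR$ identifies $\Phi^HR$ with $\bS$ for every $H$, then
\[
-\wedge X\colon\D\rightleftarrows\C\colon\Hom(X,-)
\]
is a Quillen equivalence.
\end{lemma}

\begin{proof}
Let $U$ be the derived functor of $\Hom(X,-)$. We have $\pi_*^HUY=[G/H_+\wedge X,Y]_*$, and the $G/H_+\wedge X$ are compact generators of $\Ho(\C)$. So $U$ is conservative and preserves coproducts. The natural map $Z\wedge UY\to U(Z\wedge Y)$ is an equivalence for dualisable $Z$, hence for all $Z$. Thus the derived unit is an equivalence on the modules $G/H_+\wedge R$, and so on all modules. This proves the first claim.

Under the hypothesis of the second claim, $R\to R\wedge\bS\leftarrow\bS$ are equivalences on all geometric fixed points. So $S^0_G\to R$ is the localisation map and all $R$-modules are local. The Quillen adjunction between $\SpG$ and $\C$ therefore descends to $\D$ \cite[Lemma 4.1]{PR}. Its derived unit $Z\to Z\wedge R$ is an equivalence in $\D$, and $U$ is conservative.
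\end{proof}

From now on we take $\C=\Mod(R)$, so that $\Psi(G/K_+\wedge\bS)\cong G/K_+\wedge R$ for all $K$. Fix $H\leq G$ and put $W=W_G(H)$. For a spectrum $Z$ and a local spectrum $N$, given the trivial $W$-action, define
\[
F(Z)=\bigl(\Phi^H\Psi^{-1}(G/H_+\wedge Z\wedge R)\bigr)_{hW},
\qquad
\widetilde N=\Phi^H\Psi(\rho N)\in\Sp^{BW}.
\]
Here $\rho N$ is local, since its fixed points are limits of copies of $N$. Both constructions are exact functors of homotopy categories. The functor $F$ preserves coproducts and takes values in local spectra, and $F(S^0)\cong(W_+\wedge\bS)_{hW}\cong\bS$.

\begin{proposition}\label{prop:comparison}
There are the following isomorphisms.
\begin{enumerate}
\item[(a)] $[Z,\widetilde N]_*\cong[FZ,N]_*$, naturally in $Z$ and $N$. These are non-equivariant homotopy classes.
\item[(b)] $\pi_*\Hom((G/K)^H_+,\widetilde N)^{hW}\cong\pi_*\Hom((G/K)^H_+,N)^{hW}$ for every $K\leq G$.
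\item[(c)] $\widetilde{\bS}\cong\Phi^HR$ in $\Ho(\Sp^{BW})$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both $\Ho(\D)$ and $\Ho(\Mod(R))$, smashing with $\widetilde E\PP(H|G)$ is the localisation which kills the generators indexed by the subgroups $K<H$. Since $\Psi$ matches up the generators, \eqref{eq:geom} gives $\pi_*\Phi^H\Psi(Y)\cong\pi_*\Phi^HY$. So $\Psi$ and $\Psi^{-1}$ preserve the objects killed by $\Phi^H$, and hence the maps inverted by $\Phi^H$. The unit $\bS\to\rho\bS$ is such a map. Therefore so is $R\to\Psi(\rho\bS)$, which proves (c).

For every $G$-spectrum $Y$ we have natural isomorphisms
\[
[Y,\Psi\rho N]^G_*\cong[\Psi^{-1}(Y\wedge R),\rho N]^G_*\cong[\Phi^H\Psi^{-1}(Y\wedge R),N]^{BW}_*.
\]
The right hand side vanishes if $\Phi^HY\simeq0$. By Lemma \ref{lem:rho}, the underlying $G$-spectrum of $\Psi\rho N$ is therefore $\rho\widetilde N$, and the left hand side is $[\Phi^HY,\widetilde N]_*^{BW}$. Taking $Y=G/H_+\wedge Z$ gives (a), and taking $Y=G/K_+$ gives (b).
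\end{proof}

By (a) and (c), the ring $\pi_0\Phi^HR$ is additively isomorphic to $\pi_0\bS$. Modulo torsion its additive group is thus $\Z_{(p)}$ or $\Z$, and the unit of such a ring is a generator. So the unit corresponds under (a) to an isomorphism $F(S^0)\to\bS$. We use this to identify $F(S^0)$ with $\bS$. By naturality, the composite
\begin{equation}\label{eq:unit}
[Z,S^0]_*\xrightarrow{\ \text{unit}\ }[Z,\Phi^HR]_*\cong[FZ,\bS]_*
\end{equation}
is then the map induced by $F$.

\section{The calculation}\label{sec:calculation}

We keep $H$, $W$ and $F$ as above. At the prime $2$ we rely on Roitzheim's calculation \cite{Roi07}. The following form of it is the case of the trivial group in \cite[Corollaries 5.3 and 5.5]{PR}.

\begin{proposition}[Roitzheim]\label{prop:roitzheim}
Let $p=2$. Every exact functor $\Ho(\Sp)\to\Ho(L_1\Sp)$ which takes $S^0$ to $L_1S^0$ takes $v_1^4$ to an isomorphism. Every exact endofunctor of $\Ho(L_1\Sp)$ which fixes $L_1S^0$ is bijective on $[L_1M,L_1S^0]_*$.
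\end{proposition}

Now let $p$ be odd. The group $\pi_nL_1M$ is $\Fp$ for $n\equiv0,-1\pmod q$ and is zero otherwise \cite[Section 8]{Rav84}. For either choice of $\bS$, the group $[M,\bS\wedge M]_q$ has order $p$ and is generated by $v_1$. Moreover $\alpha_1=\pinch\circ v_1\circ\incl$ is not divisible by $p$ in $\pi_{q-1}\bS$. Since $F$ is exact, we may identify $FM$ with $\bS\wedge M$ compatibly with $\incl$ and $\pinch$. It follows that
\begin{equation}\label{eq:c}
F(v_1)=c\,v_1\quad\text{and}\quad F(\alpha_1)=c\,\alpha_1\qquad\text{for some }c\in\Fp.
\end{equation}
By \eqref{eq:unit}, we have $c\neq0$ if and only if $\alpha_1$ is non-zero in $\pi_*\Phi^HR$.

\begin{proposition}\label{prop:sphere}
Let $\bS=L_1S^0$. Suppose that $p=2$, or that $p$ is odd and $F(\alpha_1)\neq0$. Then the unit identifies $\Phi^HR$ with $L_1S^0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:roitzheim} or \eqref{eq:c}, $F$ kills $V(1)$. It also kills the Moore spectra at the other primes, and hence all $K_{(p)}$-acyclic spectra. By Proposition \ref{prop:comparison}, $\Phi^HR$ is therefore $K_{(p)}$-local, and the unit extends to a map $u\colon L_1S^0\to\Phi^HR$. Furthermore $F$ restricts to an exact endofunctor of $\Ho(L_1\Sp)$ fixing $L_1S^0$. As in \eqref{eq:unit}, the map induced by $u$ on $[L_1M,-]_*$ is
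\[
F\colon[L_1M,L_1S^0]_*\longrightarrow[FL_1M,L_1S^0]_*.
\]
For $p=2$ this is bijective by Proposition \ref{prop:roitzheim}. For odd $p$ the source has the basis $\pinch\circ v_1^k$, $\alpha_1\circ\pinch\circ v_1^k$ with $k\in\Z$, and $F$ multiplies these elements by powers of $c\neq0$. So $u$ is a mod-$p$ equivalence. It is also a rational equivalence, since it is unital and both sides have rational homotopy $\Q$ in degree zero only. Both sides are $p$-local, so $u$ is an equivalence.
\end{proof}

The next result has no non-equivariant counterpart.

\begin{proposition}\label{prop:weyl}
Let $p$ be odd, and let $\bS$ be $L_1S^0$ or $S^0$. If $W$ contains an element of order $p$, then $F(\alpha_1)\neq0$.
\end{proposition}

\begin{proof}
Put $\kappa=\widetilde{K(1)}\in\Sp^{BW}$. By Proposition \ref{prop:comparison}(a), $\pi_n\kappa$ is $\Fp$ if $q\mid n$ and is zero otherwise. Since $N\mapsto\widetilde N$ is exact, we have $p\cdot\mathrm{id}_\kappa=0$ and $\Sigma^q\kappa\cong\kappa$ in $\Ho(\Sp^{BW})$. The unit of $K(1)$ gives an equivariant map $S^0\to\Phi^HR\to\kappa$, which generates $\pi_0\kappa$ by (a) and (c). For a spectrum $Y$ whose homotopy groups are $\Fp$-vector spaces, put
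\[
r(Y)=\sum_{n=0}^{q-1}\dim\pi_nY.
\]

\emph{An upper bound.} Choose $K\leq N_G(H)$ containing $H$ with index $p$, and write $(G/K)^H=\coprod_iW/C_i$. Any conjugate of $K$ that contains $H$ contains it with index $p$, as one sees by comparing dimensions and numbers of components. So each $C_i$ has order $1$ or $p$, and the orbit of the identity coset has isotropy of order $p$. Proposition \ref{prop:comparison}(b) gives
\[
\bigoplus_i\pi_*\kappa^{hC_i}\cong\bigoplus_iK(1)^{-*}(BC_i).
\]
Now $K(1)^*(BC_p)\cong K(1)^*[x]/(x^p)$ with $|x|=2$, and $r(\kappa)=r(K(1))=1$. Hence for some $C=C_i$ of order $p$, the spectrum $\kappa^{hC}$ has homotopy in even degrees only and
\begin{equation}\label{eq:upper}
r(\kappa^{hC})\leq p.
\end{equation}

\emph{A lower bound.} Suppose that $F(\alpha_1)=0$, so that $F(v_1)=0$ by \eqref{eq:c}. As $\kappa^{hC}$ is $p$-local with even homotopy, the map $S^0\to\kappa^{hC}$ extends over $BP$. As $p$ acts on $\kappa^{hC}$ by zero, it extends further over $BP\wedge M$. We obtain a $C$-equivariant map $f\colon BP\wedge M\to\kappa$, with trivial action on the source, which is bijective on $\pi_0$. The group $\pi_q(BP\wedge M)$ is generated by
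\[
S^q\xrightarrow{\incl}\Sigma^qM\xrightarrow{v_1}M\longrightarrow BP\wedge M.
\]
By Proposition \ref{prop:comparison}(a), precomposition with $v_1$ is zero on $[M,\kappa]_*$. So $f$ is zero on $\pi_q$.

Consider the map induced by $f$ on the homotopy fixed point spectral sequences $E_2^{s,t}=H^s(C;\pi_t)$. Both are concentrated in rows $t$ divisible by $q$, so the possible differentials are $d_{q+1},d_{2q+1},\dots$. The map is bijective on the row $t=0$ and zero on the row $t=q$. Hence for $\kappa$ the differential $d_{q+1}$ vanishes on the row $t=0$, and by periodicity it vanishes on all rows. Thus no non-zero class of filtration $s\leq2q$ is a boundary.

Let $x\in BP^2(BC)$ be the Euler class of a faithful character. The image of $x^j$ in $\pi_{-2j}\kappa^{hC}$ is detected by a generator of $H^{2j}(C;\pi_0\kappa)$. For $0\leq j\leq q$ it is therefore non-zero and of filtration exactly $2j$. Using periodicity, move these $q+1$ elements into degrees between $0$ and $q-1$. Their filtrations are distinct, so they are linearly independent. We get $r(\kappa^{hC})\geq q+1=2p-1$, which contradicts \eqref{eq:upper}.
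\end{proof}

\section{The Quillen equivalence}\label{sec:equivalence}

\subsection{Proof of $v_1$-local rigidity}

Let $\D=\LSpG$. For $p=2$, Theorem \ref{main}(i) follows at once from Proposition \ref{prop:sphere} and Lemma \ref{lem:morita}. For odd $p$ it is a special case of the following criterion, which extends the one in \cite{Roi07} for the trivial group.

\begin{theorem}\label{criterion}
Let $p$ be odd, and let $\Psi$, $X$ and $R$ be as in Section \ref{sec:functor}. Then $-\wedge X\colon\LSpG\to\C$ is a left Quillen equivalence if and only if $\alpha_1$ is non-zero in $\pi_*\Phi^HR$ for every $p$-exceptional subgroup $H$.
\end{theorem}

\begin{proof}
If the functor is a Quillen equivalence, then $R\simeq L_{v_1}S^0_G$ and the condition holds. For the converse, by Proposition \ref{prop:sphere} and Lemma \ref{lem:morita}, it suffices to show that $\alpha_1\neq0$ in $\pi_*\Phi^HR$ for all $H$. Suppose not. Subgroups of $G$ satisfy the descending chain condition, so there is a minimal $H$ for which $\alpha_1$ vanishes. We show that $H$ is $p$-exceptional.

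By Proposition \ref{prop:weyl}, $W_G(H)$ has no element of order $p$. So it is finite of order prime to $p$. By \eqref{eq:geom}, there is an $H$-representation $V$ with $V^H=0$ such that $\alpha_1$ already vanishes in $\pi_*^H(S^V\wedge R)$. Suppose that the identity component of $H$ is not semisimple. By \eqref{eq:isolated} there are proper subgroups $H_n$ converging to $H$. A limit point of unit vectors in the spaces $V^{H_n}$ would be fixed by $H$, so $V^{H_n}=0$ for large $n$. Applying $\Phi^{H_n}$ shows that $\alpha_1$ vanishes in $\pi_*\Phi^{H_n}R$, contrary to minimality. Hence $H$ is $p$-exceptional, which contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}, given Theorem \ref{main}]
If the identity component of $G$ is semisimple, then $G$ itself is $p$-exceptional. A subgroup with finite Weyl group contains the identity component of the centre of $G$. If that torus is non-trivial, the subgroup cannot have semisimple identity component.

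Finally, let $G$ be an extension of a finite $p$-group by a torus $T\neq1$. A subgroup $H$ with semisimple identity component is finite. It acts on the non-trivial torus $T/(T\cap H)$ through a $p$-group, so it fixes an element of order $p$. This gives an element of order $p$ in $W_G(H)$.
\end{proof}

\subsection{Proof of integral rigidity}

We use two results of Schwede. First, let $F$ be an exact endofunctor of the homotopy category of finite $p$-local spectra which fixes the sphere. Then $F$ is an equivalence if $p=2$, or if $p$ is odd and $F(\alpha_1)\neq0$; see \cite{Sch01} and \cite[Section 3]{Sch07}. Second, a stable model category whose homotopy category is triangulated equivalent to $\Ho(\Sp_{(p)})$ is Quillen equivalent to $\Sp_{(p)}$ \cite[Theorem 4.1]{Sch07}.

\begin{proof}[Proof of Theorem \ref{integral}]
Let $\D=\SpG$. By Lemma \ref{lem:morita} and \eqref{eq:unit}, we have to show for each $H$ that $F$ is bijective on $\pi_*S^0$. Since $F$ is exact and preserves coproducts, it commutes with $p$-localisation. By the first result above, it suffices to prove $F(\alpha_1)\neq0$ for every odd $p$. Proposition \ref{prop:weyl} does this unless $W$ is finite of order prime to $p$, so assume that it is.

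For a $p$-local spectrum $N$ with trivial action we have $N^{hC}\simeq N$ for all $C\leq W$. Hence $N\mapsto\rho N$ embeds $\Ho(\Sp_{(p)})$ as a localising subcategory of $\Ho(\SpG)$. Put $Y=\Psi(\rho S^0_{(p)})$ and let $T$ be its endomorphism ring spectrum as an $R$-module. The localising subcategory generated by $Y$ is triangulated equivalent to $\Ho(\Sp_{(p)})$, with $Y$ corresponding to the sphere. By \cite{SS03} it is also $\Ho(\Mod(T))$. Schwede's second result gives a Quillen equivalence between $\Mod(T)$ and $\Sp_{(p)}$.

Under this equivalence $T$ corresponds to a non-zero finite $p$-local spectrum $Z$ without self-maps of negative degree. If the mod-$p$ homology of $Z$ has bottom degree $a$ and top degree $b$, then $\pi_{a-b}\Hom(Z,Z)\neq0$ by the Hurewicz theorem. So $a=b$ and $Z$ is a wedge of spheres. It follows that $\alpha_1\neq0$ in $\pi_*T$.

The map $S^0_G\to\rho S^0_{(p)}$ induces a bijection on $[-,\rho S^0_{(p)}]^G_*$. So its image $R\to Y$ under $\Psi$ induces a $\pi_*S^0$-linear isomorphism $\pi_*T\cong\pi_*^GY$. As in the proof of Proposition \ref{prop:comparison}, $Y$ is $\rho$ applied to $\Phi^HY\simeq(\Phi^HR)_{(p)}$. Thus $\pi_*^GY$ consists of the $W$-invariants in $\pi_*(\Phi^HR)_{(p)}$, and $1\in\pi_0T$ corresponds to the unit. Hence $\alpha_1\neq0$ in $\pi_*\Phi^HR$, that is, $F(\alpha_1)\neq0$.
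\end{proof}

\section{Exotic models at odd primes}\label{sec:exotic}

In this section $p$ is odd, so $q\geq4$. A map of spaces is \emph{$k$-connected} if its homotopy fibres are $(k-1)$-connected. We call a functor a \emph{$k$-equivalence} if it is essentially surjective and $k$-connected on all mapping spaces. A $2$-equivalence induces an equivalence of homotopy $2$-categories, which are obtained by replacing mapping spaces by their fundamental groupoids.

The next lemma is due to Pstr\k{a}gowski \cite[Theorem B.6]{Pst}. We recall a short argument, based on Heller's description of exact triangles \cite{Hel68}.

\begin{lemma}\label{lem:triangulated}
An equivalence $\Theta$ between the homotopy $2$-categories of two stable $\infty$-categories induces a triangulated equivalence of homotopy categories.
\end{lemma}

\begin{proof}
Since $[\Sigma X,Y]\cong\pi_1(\Map(X,Y),0)$ naturally, the Yoneda lemma provides a natural isomorphism $\Theta\Sigma\cong\Sigma\Theta$. A cofibre sequence $X\to Y\to Z\to\Sigma X$ comes with null-homotopies of the two composites, whose difference is the loop in $\Map(X,\Sigma X)$ representing the identity. These data are preserved by $\Theta$. They give a map from the cofibre of $\Theta X\to\Theta Y$ to $\Theta Z$, compatible with the maps from $\Theta Y$ and to $\Sigma\Theta X$. Both triangles induce long exact sequences on represented functors, so this map is an isomorphism by the five lemma.
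\end{proof}

\subsection{The algebraic model}

The theorem of \cite{PP} compares the homotopy $(q-2)$-categories of $L_1\Sp$ and of Franke's model. For gluing we need a comparison that is compatible with rational objects and is better connected on maps into them. We derive this in Barkan's filtered framework \cite{Bark}, which simplifies considerably at height one.

The Adams summand $E(1)$ is a commutative ring spectrum \cite{BR05}. Let $\Lambda_\tp^\bullet=E(1)^{\wedge(\bullet+1)}$ be its Amitsur complex. Let $\Lambda_\alg^\bullet$ be the sum of the graded pieces of the Whitehead filtration of $\Lambda_\tp^\bullet$. This is a cosimplicial commutative $H\Z$-algebra with the same homotopy groups. Statements without a subscript refer to both cases. The rings $\pi_*\Lambda^m$ are concentrated in degrees divisible by $q$. They are flat over $\pi_*\Lambda^0=E(1)_*$, which has graded global dimension one. Put
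\[
\ZZ=\Tot\Mod(\Lambda^\bullet).
\]
By descent, $\ZZ_\tp\simeq L_1\Sp$ \cite{Mat16}, while $\ZZ_\alg$ is Franke's model in the form used in \cite{Bark}. Both have a conservative homological functor $\HH(Z)=\pi_*Z^0$ to $E(1)_*E(1)$-comodules. Every such comodule has injective dimension at most two \cite{Bou85}.

Let $wN=(\tau_{\geq n}N)_{n\in\Z}$ be the Whitehead filtration of a spectrum $N$. This is a lax symmetric monoidal functor to filtered spectra. The cofibre $C\tau^q$ of the $q$-fold shift map on the unit is a commutative algebra in filtered spectra \cite[Section 2]{Bark}. Put
\[
\nu N=wN\wedge C\tau^q,\qquad\text{so that}\quad(\nu N)_n=\tau_{[n,n+q-1]}N.
\]

\begin{lemma}\label{lem:formal}
The cosimplicial commutative filtered rings $\nu\Lambda^\bullet_\tp$ and $\nu\Lambda^\bullet_\alg$ are equivalent.
\end{lemma}

\begin{proof}
Let $f(n)$ be the least multiple of $q$ with $f(n)\geq n$. The $n$-th term of $\nu\Lambda^m$ has homotopy only in degree $f(n)$. Let $X^1,\dots,X^k,Y$ be filtered spectra with this property, where $k\geq0$. The space of maps $X^1\wedge\dots\wedge X^k\to Y$ is a limit of the spaces
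\[
\Map(X^1_{a_1}\wedge\dots\wedge X^k_{a_k},Y_c),\qquad a_1+\dots+a_k\geq c.
\]
Since $f(a_1)+\dots+f(a_k)\geq f(c)$, each of these is discrete and is the set of multilinear maps on homotopy groups. So a diagram of commutative algebras with this property is determined by the corresponding algebraic diagram of homotopy groups. For $\nu\Lambda^\bullet$ that diagram depends only on $\pi_*\Lambda^\bullet$.
\end{proof}

We denote the common value by $\bL^\bullet$ and put $\MM=\Tot\Mod(\bL^\bullet)$.

Every $\Lambda^0$-module $N$ is the cofibre of a map $P_1\to P_0$ of free modules which is injective on homotopy. We call this a \emph{free resolution}. The functor $w$ preserves free modules, and it preserves cofibre sequences that are short exact on homotopy. Together with flatness, this gives
\begin{equation}\label{eq:basechange}
\bL^m\wedge_{\bL^0}\nu N\simeq\nu(\Lambda^m\wedge_{\Lambda^0}N)
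\end{equation}
along each vertex of $[m]$. Hence $\nu$ defines additive functors
\[
\ZZ_\tp\xrightarrow{\ \nu_\tp\ }\MM\xleftarrow{\ \nu_\alg\ }\ZZ_\alg.
\]
They preserve cofibre sequences that are short exact under $\HH$. Note also that $\HH(Z)$ can be read off from $\nu Z$, since $\pi_nZ^0=\pi_n(\nu Z^0)_n$.

We have $\Lambda^{m+1}\simeq\Lambda^m\wedge_{\Lambda^0}\Lambda^1$, and by \eqref{eq:basechange} the same holds for $\bL^\bullet$. By the dual of \cite[Theorem 4.7.5.2]{Lur17}, the functors $Z\mapsto Z^0$ on $\ZZ$ and on $\MM$ have right adjoints $\Gamma$, where $(\Gamma J)^0$ is the base change of $J$ to $\Lambda^1$ or $\bL^1$ respectively. By \eqref{eq:basechange}, the canonical map $\nu\Gamma\to\Gamma\nu$ is an equivalence.

\begin{proposition}\label{prop:franke}
The functors $\nu_\tp$ and $\nu_\alg$ have the following properties.
\begin{enumerate}
\item[(a)] If $\HH(Z)$ has injective dimension at most $d\leq2$, then $\Map(Y,Z)\to\Map(\nu Y,\nu Z)$ is $(q-d)$-connected for all $Y\in\ZZ$.
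\item[(b)] They have the same essential image $\MM_0\subseteq\MM$.
\item[(c)] For a rational spectrum $V$, the comodule $\HH(\Lambda^\bullet\wedge V)$ is injective, and the natural map $\bL^\bullet\wedge wV\to\nu(\Lambda^\bullet\wedge V)$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $J$ be a $\Lambda^0$-module such that $\pi_*J$ is injective over $E(1)_*$. We claim that for every $\Lambda^0$-module $N$, the functor $\nu$ induces an equivalence
\[
\tau_{\leq q-1}\Map_{\Lambda^0}(N,J)\simeq\Map_{\bL^0}(\nu N,\nu J).
\]
For $N=\Sigma^n\Lambda^0$, the module $\nu N$ is free on a generator of degree $n$ and filtration $n$. So the right hand side is $\Omega^{\infty+n}\tau_{[n,n+q-1]}J$, and the claim holds. It follows for all free modules. For a free resolution of $N$, injectivity of $\pi_*J$ makes $\Map(P_0,J)\to\Map(P_1,J)$ surjective on all homotopy groups. Its fibre therefore commutes with truncation, which proves the claim. By adjunction, (a) holds for $Z=\Gamma J$ with $d=0$.

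The comodule $\HH(\Gamma J)$ is extended from $\pi_*J$, hence injective, and $[Z,\Gamma J]$ is the group of comodule maps $\HH(Z)\to\HH(\Gamma J)$. Every graded $E(1)_*$-module is realised by a $\Lambda^0$-module. So every $Z$ fits into a cofibre sequence
\begin{equation}\label{eq:adams}
Z\longrightarrow\Gamma J\longrightarrow Z'
\end{equation}
which is short exact under $\HH$, with $\pi_*J$ injective. Suppose that $\HH(Z)$ is injective. Then the idempotent of $\HH(\Gamma J)$ with image $\HH(Z)$ lifts to $\Gamma J$ and splits there. As $\HH$ is conservative, $Z$ is a retract of $\Gamma J$. This settles $d=0$. For $d>0$ the comodule $\HH(Z')$ has injective dimension at most $d-1$. Since $\nu$ preserves \eqref{eq:adams}, the five lemma proves (a) by induction.

(b) By (a), both functors are fully faithful on homotopy categories. Idempotents split in $\Ho(\ZZ)$, so both essential images are closed under retracts. For a $\Lambda^0$-module $J$, the $\bL^0$-module $\nu J$ is the cofibre of a map of free modules, and this map is determined by an algebraic free resolution of $\pi_*J$. Hence $\nu\Gamma J\simeq\Gamma\nu J$ lies in both images. Therefore so does $\nu Z$ whenever $\HH(Z)$ is injective.

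For general $Z\in\ZZ_\tp$ consider \eqref{eq:adams}. By induction on the injective dimension and by fullness, $\nu_\tp\Gamma J\to\nu_\tp Z'$ is equivalent to $\nu_\alg(g)$ for some map $g$ in $\ZZ_\alg$. As $\HH$ can be read off from $\nu$, the map $\HH(g)$ is surjective. So $\nu_\alg$ takes the fibre of $g$ to $\nu_\tp Z$. The other inclusion follows by symmetry.

(c) In both cases the comodule is $E(1)_*V$. It is an injective $E(1)_*$-module. It is also a retract of its extended comodule, because $V$ is a retract of $E(1)\wedge V$. So it is an injective comodule. The map in question is an equivalence because $V$ is a wedge of shifts of $H\Q$.
\end{proof}

In particular $\ZZ_\tp\to\MM_0\leftarrow\ZZ_\alg$ are $2$-equivalences, and both take the unit to $\bL^\bullet$. By Lemma \ref{lem:triangulated}, the unit of $\ZZ_\alg$ is a compact generator. Let $B_\tp=L_1S^0$, and let $B_\alg$ be the endomorphism ring of the unit of $\ZZ_\alg$. Then $\ZZ\simeq\Mod(B)$ in both cases, and $B_\alg$ is a commutative $H\Z$-algebra with $\pi_*B_\alg\cong\pi_*L_1S^0$. Hence $B\wedge H\Q\simeq H\Q$. For a rational spectrum $V$, the object $\Lambda^\bullet\wedge V$ corresponds to $V$, viewed as a $B$-module along $B\to H\Q$.

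\subsection{A $G$-equivariant stable exotic model}

Let $H\leq G$ be $p$-exceptional, put $W=W_G(H)$, and take $E$ and $I$ from Proposition \ref{prop:split}. The completion $\widehat S=\Hom(I,L_{v_1}S^0_G)$ is a commutative $G$-ring spectrum. By Proposition \ref{prop:split}(b) and (c), $E\wedge\widehat S$ is rational. So there is a map of commutative rings $E\wedge B\to E\wedge H\Q\to E\wedge\widehat S$. We define $R_\tp$ and $R_\alg$ as the pullbacks
\[
R=\widehat S\times_{E\wedge\widehat S}(E\wedge B).
\]
For $B=L_1S^0$ this is the fracture square associated with $E$, since a map of $E$-algebras from $E\wedge L_1S^0$ to a rational $E$-algebra is unique. Thus $R_\tp\simeq L_{v_1}S^0_G$, and $\Mod(R_\tp)$ is the $\infty$-category underlying $\LSpG$.

In both cases the completion of $R$ is $\widehat S$, and $E\wedge R\simeq E\wedge B$. The complete modules and the $E$-local modules form a recollement of $\Mod(R)$. By \cite[Section A.8]{Lur17} and Proposition \ref{prop:split}(b), $\Mod(R)$ is therefore equivalent to the $\infty$-category of triples
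\begin{equation}\label{eq:triples}
(Y,Z,\varphi),\qquad Y\in\mathcal U,\quad Z\in\ZZ^{BW},\quad\varphi\colon Z\to\Lambda^\bullet\wedge\Phi^HY.
\end{equation}
Here $\mathcal U$ is the $\infty$-category of complete $\widehat S$-modules, which is the same in both cases. We have used that $\Phi^HY$ is rational by Proposition \ref{prop:split}(c), and that $B$ acts on it through $H\Q$.

\subsection{The exotic equivalence}

Let $\NN$ be the $\infty$-category of triples
\[
(Y,m,\psi),\qquad Y\in\mathcal U,\quad m\in\MM_0^{BW},\quad\psi\colon m\to\bL^\bullet\wedge w\Phi^HY.
\]
By Proposition \ref{prop:franke}(c), applying $\nu$ to $Z$ and $\varphi$ in \eqref{eq:triples} defines functors
\begin{equation}\label{eq:zigzag}
\Mod(R_\tp)\longrightarrow\NN\longleftarrow\Mod(R_\alg).
\end{equation}

\begin{proposition}\label{prop:glue}
Both functors in \eqref{eq:zigzag} are $(q-2)$-equivalences. Their values on $G/K_+\wedge R_\tp$ and $G/K_+\wedge R_\alg$ are equivalent, naturally for all stable maps of degree zero between orbits.
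\end{proposition}

\begin{proof}
The order of $W$ is prime to $p$. So for objects of $\ZZ$ or $\MM$ with $W$-action, the homotopy groups of the equivariant mapping space are the $W$-invariants of the non-equivariant ones, and taking invariants is exact. Hence Proposition \ref{prop:franke}(a) also holds for $\nu\colon\ZZ^{BW}\to\MM_0^{BW}$. The essential image of this functor is closed under retracts, as before. It contains the induced objects $W_+\wedge m$, because $\nu$ is additive. Every object of $\MM_0^{BW}$ is a retract of an induced one, so the functor is essentially surjective. It is also full on homotopy categories, so every $\psi$ lifts to some $\varphi$. Thus the functors in \eqref{eq:zigzag} are essentially surjective.

The space of maps between two triples \eqref{eq:triples} is the pullback
\[
\Map(Y_1,Y_2)\times_{\Map(Z_1,\,\Lambda^\bullet\wedge\Phi^HY_2)}\Map(Z_1,Z_2),
\]
and similarly in $\NN$. The comparison map is the identity on the left factor and is $(q-2)$-connected on the right factor. On the base it is $q$-connected, by Proposition \ref{prop:franke}(a) and (c). So it is $(q-2)$-connected on the pullback.

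Now let $O=G/K_+$. As $W$ is finite, $P=\Phi^HO$ is a finite wedge of copies of $S^0$. Put $V=\Phi^H(O\wedge\widehat S)$, and let $u\colon P\to V$ be induced by the unit of $\widehat S$. Since $O$ is dualisable, $O\wedge\widehat S$ is complete, and the module $O\wedge R$ corresponds to the triple
\[
(O\wedge\widehat S,\ \Lambda^\bullet\wedge P,\ \Lambda^\bullet\wedge u).
\]
Let $P(0)$ be the filtered spectrum which is $P$ in filtrations $n\leq0$ and zero otherwise. As $P$ is connective, there is a natural map $P(0)\to wP$. The composite
\[
\bL^\bullet\wedge P(0)\longrightarrow\bL^\bullet\wedge wP\longrightarrow\nu(\Lambda^\bullet\wedge P)
\]
is an equivalence, because it is one for $P=S^0$. The second map is the natural transformation of Proposition \ref{prop:franke}(c), which is defined on all spectra. So the image of $O\wedge R$ in $\NN$ is, naturally in $O$, the triple
\[
\bigl(O\wedge\widehat S,\ \bL^\bullet\wedge P(0),\ \bL^\bullet\wedge(P(0)\to wP\xrightarrow{wu}wV)\bigr).
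\]
This description is the same for $R_\tp$ and $R_\alg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Represent the associative ring underlying $R_\alg$ by a cofibrant orthogonal $G$-ring spectrum, and let $\C$ be its category of modules. This is a cofibrantly generated, proper, $G$-spectral model category \cite[Section III.7]{MM02}, with underlying $\infty$-category $\Mod(R_\alg)$. Here we use the standard rectification of rings and modules, see \cite[Theorems 4.1.8.4 and 4.3.3.17]{Lur17}.

Since $q-2\geq2$, Proposition \ref{prop:glue} and Lemma \ref{lem:triangulated} give a triangulated equivalence
\[
\Psi\colon\Ho(\LSpG)\longrightarrow\Ho(\C).
\]
They also give isomorphisms $\Psi(L_{v_1}G/K_+)\cong G/K_+\wedge R_\alg$ which are natural for all stable maps of degree zero between orbits. Taking $K=G$ shows that $\Psi(L_{v_1}S^0_G)\cong R_\alg$. So $\Psi$ is orbit-preserving and has the required naturality.

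A zig-zag of Quillen equivalences commutes with smashing with finite spectra, and $V(1)$ annihilates every object of $\LSpG$. On the other hand, $\Phi^H(V(1)\wedge R_\alg)\simeq V(1)\wedge B_\alg$. As $B_\alg$ is an $H\Z$-algebra and $H\Z\wedge v_1$ is null as a map of $H\Z$-modules, this spectrum has $M\wedge B_\alg$ as a retract. The latter is non-zero because $\pi_0B_\alg\cong\Z_{(p)}$. Hence $\C$ is not Quillen equivalent to $\LSpG$, even non-equivariantly.
\end{proof}

\begin{thebibliography}{CKKP22}

\bibitem[BR05]{BR05} A. Baker and B. Richter, \emph{On the $\Gamma$-cohomology of rings of numerical polynomials and $E_\infty$ structures on $K$-theory}, Comment. Math. Helv. 80 (2005).

\bibitem[BS17]{BS17} P. Balmer and B. Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. 208 (2017).

\bibitem[Bar23]{Bark} S. Barkan, \emph{Chromatic homotopy is monoidally algebraic at large primes}, arXiv:2304.14457.

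\bibitem[Bou79]{Bou79} A. K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).

\bibitem[Bou85]{Bou85} A. K. Bousfield, \emph{On the homotopy theory of $K$-local spectra at an odd prime}, Amer. J. Math. 107 (1985).

\bibitem[Bre72]{Bre72} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CKKP22]{CKKP} B. Csik\'os, T. K\'atay, A. Kocsis and M. P\'alfy, \emph{Compact Lie groups isolated up to conjugacy}, arXiv:2209.15389.

\bibitem[tD87]{tD87} T. tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem[Fra96]{Fra96} J. Franke, \emph{Uniqueness theorems for certain triangulated categories possessing an Adams spectral sequence}, preprint, 1996.

\bibitem[GS96]{GS96} J. P. C. Greenlees and H. Sadofsky, \emph{The Tate spectrum of $v_n$-periodic complex oriented theories}, Math. Z. 222 (1996).

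\bibitem[Hel68]{Hel68} A. Heller, \emph{Stable homotopy categories}, Bull. Amer. Math. Soc. 74 (1968).

\bibitem[HSm98]{HS98} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem[HSa96]{HS96} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[Ish18]{Ish} J. Ishak, \emph{Rigidity of the $K(1)$-local stable homotopy category}, arXiv:1807.03175.

\bibitem[Kuh04]{Kuh04} N. J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004).

\bibitem[LMS86]{LMS} L. G. Lewis, J. P. May and M. Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Lur17]{Lur17} J. Lurie, \emph{Higher algebra}, version of September 2017.

\bibitem[MM02]{MM02} M. A. Mandell and J. P. May, \emph{Equivariant orthogonal spectra and $S$-modules}, Mem. Amer. Math. Soc. 159 (2002).

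\bibitem[Mat16]{Mat16} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

\bibitem[Pat16]{Pat16} I. Patchkoria, \emph{Rigidity in equivariant stable homotopy theory}, Algebr. Geom. Topol. 16 (2016); arXiv:1403.5191.

\bibitem[Pat17]{Pat17} I. Patchkoria, \emph{On exotic equivalences and a theorem of Franke}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem[PP21]{PP} I. Patchkoria and P. Pstr\k{a}gowski, \emph{Adams spectral sequences and Franke's algebraicity conjecture}, arXiv:2110.03669.

\bibitem[PR17]{PR} I. Patchkoria and C. Roitzheim, \emph{Rigidity and exotic models for $v_1$-local $G$-equivariant stable homotopy theory}, arXiv:1705.03855.

\bibitem[Pst18]{Pst} P. Pstr\k{a}gowski, \emph{Chromatic homotopy is algebraic when $p>n^2+n+1$}, arXiv:1810.12250.

\bibitem[Rav84]{Rav84} D. C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984).

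\bibitem[Roi07]{Roi07} C. Roitzheim, \emph{Rigidity and exotic models for the $K$-local stable homotopy category}, Geom. Topol. 11 (2007).

\bibitem[Sch01]{Sch01} S. Schwede, \emph{The stable homotopy category has a unique model at the prime $2$}, Adv. Math. 164 (2001).

\bibitem[Sch07]{Sch07} S. Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. 166 (2007).

\bibitem[SS03]{SS03} S. Schwede and B. Shipley, \emph{Stable model categories are categories of modules}, Topology 42 (2003).

\end{thebibliography}
\end{document}
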